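\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title{\textbf{The word problem in automorphism groups of free groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\hole}{\diamond}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}[theorem]

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\begin{document}
\maketitle

\begin{abstract}
Let $F_k$ be the free group of rank $k$. We prove that the word problems in $\Aut(F_k)$ and $\Out(F_k)$ are solvable in deterministic time $O(n(\log n)^c)$, where $c$ is an absolute constant. The model of computation is a random access machine with registers of $O(\log n)$ bits. In the same time, one can describe all subwords of the input that represent the identity of $\Aut(F_k)$. The proof rests on a geometric fact: outside a bounded number of ranges of scales, the words produced by a short sequence of Nielsen moves have boundedly many beginnings and endings.

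\vspace{0.2cm}\textit{2020 Mathematics Subject Classification}: 20F10, 20F28, 20E08, 68W32
\end{abstract}

\section{Introduction}

Let $F_k$ be the free group of rank $k\geq 2$. The groups $\Aut(F_k)$ and $\Out(F_k)$ are finitely generated, and their word problem asks whether a given product of $n$ generators is the identity. One can solve it by applying the product to a basis of $F_k$, but the resulting words may have exponential length. We measure time on a deterministic random access machine with registers of $O(\log n)$ bits, so arithmetic on long integers is not free. We write $\tO(f(n))$ for $O(f(n)(\log n)^c)$ with an absolute constant $c$.

Kapovich, Myasnikov, Schupp and Shpilrain \cite{KMSS} asked for the worst-case complexity of the word problem in $\Aut(F_k)$. The usual sources of fast algorithms are unavailable: for $k\geq3$, this group is not linear \cite{FP} and has exponential Dehn function \cite{BV}. Schleimer \cite{Schleimer} proved that polynomial time suffices for both $\Aut(F_k)$ and $\Out(F_k)$, using the algorithms of Plandowski \cite{Plandowski} and Lohrey \cite{Lohrey} for compressed words. Such methods perform about $n$ operations on words whose lengths are $n$-bit numbers, and we are not aware of a published bound of the form $O(n^{2-\varepsilon})$, even with randomization.

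For mapping class groups, Farb \cite[Question~3.1]{Farb} asked whether the word problem is solvable in subquadratic time. Bell and Schleimer \cite{BS} recently obtained the bound $O(n\log^3n)$, on a multi-tape Turing machine. Their algorithm describes a curve on a surface by a bounded number of integer coordinates. We obtain a quasilinear bound for free groups, where no such coordinates are at hand.

\begin{theorem}\label{thm:main}
For every $k\geq2$, the word problems in $\Aut(F_k)$ and $\Out(F_k)$ are solvable in deterministic time $\tO(n)$.
\end{theorem}

This is optimal up to the power of the logarithm. That power is large, and we have not tried to reduce it.

\begin{corollary}\label{cor:ext}
Let $1\to F_k\to G\to Q\to1$ be an exact sequence of finitely generated groups, $k\geq 2$. If the word problem in $Q$ is solvable in time $\tO(n)$, then so is the word problem in $G$.
\end{corollary}

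The algorithm also compares all prefixes of its input with one another.

\begin{theorem}\label{thm:labels}
Given a word $\sigma_1\ldots\sigma_n$ in the generators of $\Aut(F_k)$, one can compute in deterministic time $\tO(n)$ integers $l_0,\ldots,l_n$ such that, for $s<t$, we have $l_s=l_t$ if and only if $\sigma_{s+1}\ldots\sigma_t$ represents the identity.
\end{theorem}

The proofs start from a familiar scheme. A word is cut into blocks by a local rule, every block is replaced by one symbol, and the process is repeated. A multiplication changes each level only near the junction. Since there are almost $n$ levels, this gives nearly quadratic time. We show that almost all of this work is repetition. Away from a few scales, the words on the two sides of a junction come from a bounded list (Section~\ref{sec:tree}). The junction itself may be new every time, so we choose the cutting rule to be indifferent to the identity of the newest symbol (Section~\ref{sec:parse}). After this symbol is erased, only $\tO(n)$ different situations occur on all dyadic ranges of levels (Section~\ref{sec:count}), and the results can be stored and reused (Section~\ref{sec:fast}).

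Several ingredients come from earlier work. Locally consistent parsing of dynamic strings was developed in \cite{MSU,ABR,GKKLS}, and minimal windows were used to select positions in \cite{SWA,KK}. Section~\ref{sec:tree} contains quantitative versions of the index count of Gaboriau and Levitt \cite{GL} and of Abhyankar's inequality for valuations \cite{Abhyankar}. Counting light edges in a trie is the device of \cite{CGL}, and storing the results of recursive calls at all dyadic scales goes back to Gosper \cite{Gosper}.

\section{Time complexity and operations on words}\label{sec:ops}

Fix a basis $x_1,\ldots,x_k$ of $F=F_k$. Implied constants may depend on $k$. All tables are balanced search trees. The \textit{positions} of a string $x$ are $0,\ldots,|x|$, and $x[p,q)$ is the factor between the positions $p$ and $q$.

The automorphisms $x_i\mapsto x_i^{-1}$ and $x_i\mapsto x_ix_j$, $i\neq j$, fixing the other letters, generate $\Aut(F)$ as a monoid. We may assume that the input $\sigma_1\ldots\sigma_n$ is written in these generators. By allowing idle steps, we also assume that $n$ is a large power of two. Let $X_i(t)$ be the reduced word for $\sigma_1\circ\cdots\circ\sigma_t(x_i)$. The $t$th \textit{step} either inverts some $X_i$ or replaces it by the reduced product $X_iX_j$.

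We keep each word together with its inverse and use three operations:
\begin{itemize}
\item \textit{concatenation} $(u,v)\mapsto uv$;
\item \textit{left cancellation} $(A,B)\mapsto(A',B')$, where $A=PA'$, $B=PB'$, and $P$ is the longest common prefix of $A$ and $B$;
\item \textit{right cancellation}, which removes the longest common suffix.
\end{itemize}
To multiply $X_i$ by $X_j$, we apply left cancellation to $(X_i^{-1},X_j)$ and right cancellation to $(X_i,X_j^{-1})$, and perform two concatenations. Two words are equal if and only if cancellation makes both of them empty.

Let $\varphi=\sigma_1\circ\cdots\circ\sigma_n$. Suppose that $\varphi(x)=gxg^{-1}$ for all $x\in F$, where $g$ is reduced. For some $i\in\{1,2\}$, the word $g$ does not end with $x_i^{\pm1}$, and then $g$ is the longest common prefix of $\varphi(x_i)$ and $\varphi(x_i)^{-1}$. These two candidates for $g$ can be computed from $P=A(A')^{-1}$ and tested on the basis. Hence, one \textit{final step}, consisting of $O(1)$ operations, decides whether $\varphi$ is trivial and whether it is inner.

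It remains to perform these $O(n)$ operations quickly. The \textit{words of a step} are the arguments and results of its operations, together with the removed prefixes and suffixes. Let $\mathcal W$ be the set of all factors of the words of all steps. Their lengths are $2^{O(n)}$.

\begin{lemma}\label{lem:powers}
There is $L=O(n)$ such that no word in $\mathcal W$ contains the $L$th power of a nonempty word.
\end{lemma}
\begin{proof}
By the bounded cancellation lemma \cite{Cooper}, for every automorphism $\sigma$ there is a constant $C$ with the following property: if $uv$ is reduced, then at most $C$ letters of each of the reduced words $\sigma(u)$ and $\sigma(v)$ cancel in their product. Choose one $C$ for the inverses of all generators. If a reduced word $w$ contains $u^e$, then the reduced word $\sigma(u^e)$ contains an $e$th power, and $\sigma(w)$ retains it except for at most $C$ letters at each end. Thus, the exponent drops by at most $2C$. Applying $\sigma_1^{-1},\ldots,\sigma_t^{-1}$ turns $X_i(t)$ into a letter, so the exponents in $X_i(t)$ are at most $2Ct+1$. Every word in $\mathcal W$ is a concatenation of $O(1)$ factors of the words $X_i(t)^{\pm1}$.
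\end{proof}

Strings of polynomial length will be handled by standard means.

\begin{lemma}\label{lem:tools}
Consider strings of length $n^{O(1)}$ over an ordered alphabet whose letters have names and weights of $O(\log n)$ bits. In a sequence of $n^{O(1)}$ of the following operations, each can be performed deterministically in time $\tO(1)$, without destroying its arguments:
\begin{enumerate}
\item create a one-letter string, concatenate two strings, or extract a factor;
\item find the longest common prefix of two strings, or obtain an integer identifier of a string, where identifiers are equal exactly for equal strings;
\item find the total weight of a string, or the first occurrence of its greatest letter other than a fixed letter $\#$;
\item given $x$, $\ell$ and an interval $I\subseteq[0,|x|-\ell]$, find the first $p\in I$ for which $x[p,p+\ell)$ is lexicographically least.
\end{enumerate}
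\end{lemma}
\begin{proof}
The deterministic structure of Mehlhorn, Sundar and Uhrig \cite{MSU} supports item 1 and equality tests. Its $m$th operation takes time $O(\log \ell\,(\log m\log^*m+\log \ell))$ on strings of length $\ell$. In addition, we represent every string by a persistent balanced binary tree, whose nodes store their strings in this structure, their lengths, weights and greatest letters other than $\#$. This gives item 3. Common prefixes are found by binary search, and identifiers are assigned by keeping the strings in a search tree in lexicographic order.

For item 4, we follow \cite{INIBT}. A node with the string $y$ stores a list of $O(\log n)$ nonempty suffixes of $y$. We require that, for every string $y'$, the list contains the nonempty suffix $s$ minimizing $sy'$. To construct it, combine the lists of the two children. If two candidates differ at some position, delete the greater one. If two remaining candidates satisfy $|s|<|s'|<2|s|$, then $s=ts''$ and $s'=tts''$ for some nonempty $t,s''$. In this case, $sy'<s'y'$ implies $s''y'<sy'$, and we delete $s$. The lengths of consecutive survivors at least double, as required.

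The interval $I$ is covered by $O(\log n)$ nodes, so we can find the least suffix of $x$ starting in $I$. It begins with the least factor of length $\ell$. Binary search over the initial parts of $I$ gives the first position of this factor.
\end{proof}

\section{Nielsen moves and the Cayley tree}\label{sec:tree}

In this section, we show that the words appearing during a short interval of time have few beginnings, however complicated the basis is at the start of the interval.

\begin{proposition}\label{prop:germs}
For every interval of $m$ steps, not including the final one, there exist a number $N=2^{O(m)}$ and at most $4k$ positive numbers, called \emph{scales}, with the following property. Let $\Delta$ and $\Lambda\geq(L+2)\Delta$ be positive integers such that no scale lies in $[\Delta/N,\Lambda]$. Then there is a set $\Gamma$ of at most $6k$ words of length $\Lambda-2\Delta$ such that every word of these steps, as well as its inverse, either has length at most $\Delta$ or begins with $s\gamma$, where $|s|\leq3\Delta$ and $\gamma\in\Gamma$.
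\end{proposition}
\begin{proof}
We work in the Cayley tree of $F$ with respect to $x_1,\ldots,x_k$. The left action of $F$ is free and preserves the labels of paths. For a finite set $U\subset F$, let $M(U)$ consist of $U$ and the branch points of its convex hull. Note that $|M(U)|\leq2|U|$.

Let $Y_1,\ldots,Y_k$ be the basis at the start of the interval. Write all elements $X_i(t)^{\pm1}$, from the start to the end of the interval, as reduced words in this basis. Their lengths are at most $2^m$. Let $U$ be the set of elements represented by the factors of these words, including $1$. Every word of our steps labels a geodesic between two points of $M(U)$. Indeed, the words $P,A',B'$ label the legs of the tripod spanned by $1,X_i^{-1},X_j$, and the words of the right cancellation are their inverses. Put
\[
U^+=U\cup\bigcup_i Y_i^{\pm1}U,\qquad N_0=4|U^+|=2^{O(m)}.
\]

\textit{The scales.} The points of $M(U^+)$ divide the hull of $U^+$ into fewer than $N_0$ segments. For such a segment $[p,q]$, choose $a,b\in U^+$ so that $[a,b]$ meets it exactly in $p$, and choose $a',b'$ similarly for $q$. Then
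\begin{equation}\label{eq:four}
2d(p,q)=d(a,a')+d(b,b')-d(a,b)-d(a',b').
\end{equation}
Each distance on the right is the length $|g|$ of an element whose $Y$-length is at most $\ell=2^{m+1}+2$.

Choose $2k$ distinct lines in $\mathbb Q^2$, indexed by the letters $x_i^{\pm1}$. Let $\Pi_x$ be the projection onto the line of $x$ along the line of $x^{-1}$. The formula $\theta(x)=z\Pi_x+z^{-1}\Pi_{x^{-1}}$ defines a homomorphism $\theta:F\to SL_2(\mathbb Q[z,z^{-1}])$. The product of these rank one projections along a reduced word is nonzero. Hence, some entry of $\theta(g)$ has degree exactly $|g|$. By (\ref{eq:four}), twice the length of any segment equals $\deg f-\deg f'$, where $f,f'\neq0$ are polynomials of total degree at most $2\ell$ in the $d=4k$ entries of the matrices $\theta(Y_i)$.

Suppose that there are $d+1$ segments, each at least $Q$ times longer than the preceding one, where $Q\geq 2$ is an integer. Take such $f_j,f'_j$ for each of them. The $Q^{d+1}$ products
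\[
\prod_{j=1}^{d+1}f_j^{\,e_j}(f'_j)^{Q-1-e_j},\qquad 0\leq e_j<Q,
\]
have different degrees in $z$, so they are linearly independent. They lie in a space of dimension at most $(2\ell(d+1)Q)^d$. This is impossible for $Q=(2\ell(d+1))^d+1=2^{O(m)}$. Therefore, the lengths of all segments are covered by at most $4k$ intervals $[\lambda,Q\lambda)$. We take these numbers $\lambda$ as the scales and put $N=QN_0^2$.

\textit{Clusters.} Let $\Delta,\Lambda$ be as in the statement, and put $\epsilon=\Delta/N_0$. Every distance between points of $M(U^+)$ is either at most $\epsilon$ or at least $\Lambda$. In particular, being at distance at most $\epsilon$ is an equivalence relation on $M(U^+)$.

Let $K$ be the hull of $U$, and put
\[
V=K\cap M(U^+),\qquad K_i=K\cap Y_i^{-1}K,\qquad V_i=K_i\cap M(U\cup Y_i^{-1}U).
\]
Then $1\in V_i$ and $V_i\cup Y_iV_i\subseteq V$. The set $V$ contains all leaves and branch points of $K$. The same holds for $V_i$ and $K_i$. Indeed, at a point of $K_i\setminus V_i$, the hull of $U\cup Y_i^{-1}U$ has only two directions, and both of them belong to each of $K$ and $Y_i^{-1}K$.

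The set $V$ divides $K$ into short segments, of length at most $\epsilon$, and long ones, of length at least $\Lambda$. We call the equivalence classes in $V$ the \textit{clusters} of $K$. An oriented long segment is an \textit{exit} of the cluster where it starts. Clusters and exits of $K_i$ are defined in the same way using $V_i$. Contracting the short segments leaves a tree, so for each of $K,K_1,\ldots,K_k$ we have
\begin{equation}\label{eq:tree}
\#\text{exits}-2\,\#\text{clusters}=-2.
\end{equation}

We define two graphs. The vertices of $\mathcal G$ are the clusters of $K$. Every cluster $C$ of $K_i$ gives an edge labeled $Y_i$, from the cluster containing $C$ to the cluster containing $Y_iC$. The vertices of $\mathcal E$ are the exits of $K$. Every exit $f$ of $K_i$ gives an edge labeled $Y_i$, from the first exit of $K$ along the path $f$ to the first exit of $K$ along the path $Y_if$. There is a natural map $\mathcal E\to\mathcal G$ preserving labels. In both graphs, a vertex has at most one incoming and one outgoing edge with each label. Thus, a path has no backtracking if and only if it reads a reduced word in the $Y_i$.

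\textit{The graph $\mathcal E$ is a forest.} Parametrize the exits by arc length. If an edge labeled $Y_i$ goes from $e$ to $e'$, then $Y_ie(s)=e'(s+\delta)$ for $\epsilon\leq s\leq\Lambda-\epsilon$, where $|\delta|\leq\epsilon$. The graph has at most $N_0$ vertices. Hence, a simple path or a simple cycle from $e$ to $e'$ gives $g\in F$ and $\delta$ with
\begin{equation}\label{eq:shift}
g\,e(s)=e'(s+\delta)\quad\text{for }\Delta\leq s\leq\Lambda-\Delta,\qquad|\delta|\leq\Delta.
\end{equation}
For a cycle, $g\neq1$, and so $\delta\neq0$. Then the label of $e$ has a factor of length $\Lambda-2\Delta\geq L\Delta$ with period $|\delta|$. But $U$ is closed under taking prefixes in the basis $Y$, so $K$ is a union of geodesics $[u,uY_i^{\pm1}]$ with endpoints in $U$. Therefore, the label of $e$ is a factor of some $Y_i^{\pm1}$. This contradicts Lemma~\ref{lem:powers}.

\textit{The count.} For a component $\Omega$ of $\mathcal G$, let $c(\Omega)$ be the number of components of $\mathcal E$ over it. Since $\mathcal E$ is a forest, (\ref{eq:tree}) gives
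\[
\sum_\Omega\bigl(c(\Omega)-2\chi(\Omega)\bigr)=\chi(\mathcal E)-2\chi(\mathcal G)=2k-2.
\]
Call $\Omega$ \textit{essential} if one of its clusters meets $M(U)$. Since $U$ is closed under taking suffixes, all clusters meeting $U$ lie in one component $\Omega_0$. Its term in the sum is at least $c(\Omega_0)-2$.

Let $\Omega\neq\Omega_0$. If $\Omega$ is not a tree, its term is at least $c(\Omega)$. If it is a tree, then different exits of one cluster lie in different components of $\mathcal E$, because a simple path between them would project to a closed path without backtracking. A cluster in $\Omega$ contains no leaf of $K$. So it has at least two exits, and at least three if it contains a branch point. Thus, the term $c(\Omega)-2$ is nonnegative, and it is at least $c(\Omega)/3$ when $\Omega$ is essential. It follows that at most $6k$ components of $\mathcal E$ lie over essential components.

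Choose an exit $e$ in each of these components, and let $\Gamma$ consist of the labels of the paths $e([\Delta,\Lambda-\Delta])$. A geodesic between points of $M(U)$ either has length at most $\epsilon$, or runs through an exit of its initial cluster after a distance of at most $\epsilon$. The statement now follows from (\ref{eq:shift}).
\end{proof}

\section{Parsing reduced words}\label{sec:parse}

\subsection{Levels and blocks}

Put $\rho=n^5$. For $w\in\mathcal W$, we define strings $w^{(0)}=w,w^{(1)},w^{(2)},\ldots$. The string $w^{(h)}$ is a concatenation of \textit{cells} $a\#^{\omega(a)-1}$. Here $a$ is a \textit{symbol of level $h$}, its \textit{width} $\omega(a)$ is a power of two, and $\#$ is a filler. The symbols of each level are linearly ordered. The filler is not a symbol, and in lexicographic comparisons it exceeds all symbols. The symbols of level $0$ are the letters $x_i^{\pm1}$, with width $1$.

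\begin{definition}
The \textit{window} at a position $p$ of a string $x$ is $x[p,p+2\rho)$. The position $p$ is a \textit{local minimum} if its window is less than the windows at the $\rho$ preceding positions and not greater than those at the $\rho$ following positions. An occurrence of a symbol is \textit{dominant} if, among the symbols at distance less than $10\rho$, it is greater than those on the left and not less than those on the right. A position $p$ is \textit{marked} if either
\begin{enumerate}[(a)]
\item it is a local minimum and there is no dominant occurrence at distance less than $5\rho$, or
\item it is the position of the first symbol at distance at least $3\rho$ to the right of a dominant occurrence.
\end{enumerate}
Marks are defined for $15\rho\leq p\leq|x|-15\rho$. A \textit{cut} is a marked position with $16\rho\leq p\leq|x|-16\rho$.
\end{definition}

The widths will be much smaller than $\rho$. Hence, being marked depends only on $x[p-15\rho,p+15\rho)$, marked positions are boundaries of cells, and any two of them are more than $\rho$ apart. The cuts of a factor of $x$ are exactly those cuts of $x$ that lie in this factor at distance at least $16\rho$ from its ends.

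For consecutive cuts $p<p'$, we call $x[p-\rho,p'+\rho)$ a \textit{block} of $x$, and $x[p,p')$ its \textit{core}. The symbols of level $h+1$ are the blocks of the strings $w^{(h)}$. The string $w^{(h+1)}$ is formed by the cells of the consecutive blocks of $w^{(h)}$.

Replacing consecutive cells of $w^{(h+1)}$ by their cores gives a factor of $w^{(h)}$, called their \textit{expansion}. We can continue to any lower level. Let $\|a\|$ be the length of the expansion of $a$ to level $0$. For symbols of level $h$, we require
\begin{equation}\label{eq:width}
\|a\|/4\leq\omega(a)\rho^h\leq\|a\|.
\end{equation}
Such a width exists: cores are longer than $\rho$, and so $\|a\|\geq\rho^h$ by induction. The next lemma holds for any orders and any widths satisfying (\ref{eq:width}).

\begin{lemma}\label{lem:parse}
There is $b=O(n^2)$ such that, for all $h$ and all $w,uv\in\mathcal W$:
\begin{enumerate}
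\item the widths at level $h$ are at most $4b$; in particular, any $200$ cells have total length less than $\rho$;
\item $(uv)^{(h)}=u^{(h)}Z_hv^{(h)}$, where the \emph{zone} $Z_h$ consists of at most $34$ cells;
\item every factor of $w^{(h)}$ of length $b\rho$ has a cut;
\item $w^{(h)}$ is empty if $|w|<\rho^h$, and has a cut if $|w|\geq\rho^{h+2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove items 1--3 by induction on $h$. Items 1 and 2 are trivial for $h=0$. Assume them at level $h$.

A factor of length $(L+2)\rho$ with period at most $\rho$ contains the $L$th power of a nonempty sequence of cells. Its expansion contradicts Lemma~\ref{lem:powers}, so there are no such factors.

Put $\ell=(L+60)\rho$. A factor of length $\ell$ at level $h$ first appears in the result $uv$ of a concatenation, and there it lies in neither $u^{(h)}$ nor $v^{(h)}$. By item 2, there are $O(n\ell)$ such factors altogether. Hence, for a suitable $b=O(nL)$ independent of $h$, a factor of length $b\rho$ contains two occurrences of the same string of length $\ell$, at some distance $d>0$. They span a string $y$ of length $d+\ell$ with period $d$. Extend $y$ periodically in both directions, and consider the least window of the extension.

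Suppose that every occurrence of this window is preceded by another one at distance at most $\rho$. By the periodicity lemma of Fine and Wilf, all gaps between consecutive occurrences equal the least period of the window. Then $y$ has period at most $\rho$, which is impossible. So some occurrence is a local minimum. Translating it by a multiple of $d$, we get a local minimum of $y$ at distance at least $30\rho$ from its ends. Either this position is marked, or a dominant occurrence near it produces a mark within distance $9\rho$. This proves item 3.

By item 3, cores are shorter than $b\rho$. So $\|a\|\leq4b\rho^{h+1}$ at level $h+1$, which gives item 1 there. The cuts of $u^{(h)}Z_hv^{(h)}$ that come from neither $u^{(h)}$ nor $v^{(h)}$ lie in an open interval of length at most $33\rho$ around $Z_h$. There are at most $33$ of them, which gives item 2 at level $h+1$.

The first part of item 4 follows from $\|a\|\geq\rho^h$. In passing from level $j$ to level $j+1$, we discard cells of total length at most $2b\rho$. They account for at most $8b\rho^{j+1}$ letters. Thus, if $w^{(h)}$ has no cut, then $|w|\leq16b\rho^h+4b\rho^{h+1}<\rho^{h+2}$.
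\end{proof}

The \textit{head} of a string is its prefix ending $16\rho$ after the first cut, and the \textit{tail} is its suffix starting $16\rho$ before the last cut. If there are no cuts, both are the whole string. We denote the head and tail of $w^{(h)}$ by $H_h(w)$ and $T_h(w)$. Their lengths are at most $b\rho$. The \textit{height} $\eta(w)$ is the least $h$ such that $w^{(h)}$ has no cut; the strings above this level are empty. The heads and tails at all levels determine $w$.

For a pair $(u,v)$ with $uv\in\mathcal W$, put
\[
S_h=T_h(u)\,Z_h\,H_h(v).
\]
The proof above shows that $Z_{h+1}$ consists exactly of the cells of the blocks of $S_h$.

\subsection{Pivots}

The purpose of dominant occurrences is the following property.

\begin{lemma}\label{lem:pivot}
Suppose that $T_h(u)$ and $H_h(v)$ have cuts, and that the greatest symbol of $S_h$ occurs only in $Z_h$. Then $Z_h$ lies in the core of one block, and every other block of $S_h$ lies in $T_h(u)$ or in $H_h(v)$. For fixed $T_h(u)$ and $H_h(v)$, there are $\tO(1)$ possibilities for the sequences of blocks before and after this block.
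\end{lemma}
\begin{proof}
The first occurrence $q$ of the greatest symbol is dominant. Other dominant occurrences are at distance at least $10\rho$ from it, so all cuts are at distance at least $3\rho$ from $q$. Since $|Z_h|<\rho$, the first statement follows.

Fix the widths of the cells of $Z_h$ and the cell containing $q$; there are $\tO(1)$ choices. The local minima at distance at least $5\rho$ from $q$ do not depend on the symbols of $Z_h$. Neither do the dominant occurrences at distance at least $11\rho$. On each side, at distances between $10\rho$ and $11\rho$, only the first occurrence of the greatest symbol there can be dominant. This leaves at most four possibilities for the cuts.
\end{proof}

We now specify the orders. Number the concatenations in the order of execution. A symbol of positive level is \textit{created} by the first concatenation in whose result it appears. The symbols of a given level created by the concatenation $t$ get the names $(t,1),(t,2),\ldots$, with the exception defined below. Letters get the names $(0,1),\ldots,(0,2k)$. Names are ordered lexicographically, so newer symbols are greater.

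\begin{definition}
Suppose that, in the concatenation $t$, both $T_h(u)$ and $H_h(v)$ have cuts and $Z_h$ contains a symbol created by $t$. Then Lemma~\ref{lem:pivot} applies, and the block containing $Z_h$ is new. We call it the \textit{pivot} $\pi_{h+1}(t)$ and give it the name $(t,\infty)$.
\end{definition}

The pivot $\pi_h(t)$ occurs once in $(uv)^{(h)}$ and is its greatest symbol. If $t$ has a pivot at some level, then it has pivots at all higher levels up to $\min(\eta(u),\eta(v))$.

The \textit{trace} of $t$ is a sequence indexed by levels. If $\pi_h(t)$ and $\pi_{h+1}(t)$ exist, its entry at level $h$ is the block $\pi_{h+1}(t)$ with the symbol $\pi_h(t)$ replaced by a placeholder $\hole$. Otherwise, the entry is blank. Such replacements always keep the fillers.

To specify the widths, we attach to each symbol $a$ of level $h$ a weight $\mu(a)\in n^{-2}\mathbb Z$ such that
\[
(1-2h/n^2)\|a\|\leq\mu(a)\rho^h\leq\|a\|.
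\]
Letters have weight $1$. For a block, we add the weights in its core, divide by $\rho$, and round down. For $\pi_{h+1}(t)$, we leave out the weight of $\pi_h(t)$, if the latter exists. That weight is at most $16b$, so the omission and the rounding together lose at most $2n^{-2}$, and the inequalities follow by induction. Let $\omega(a)$ be the largest power of two not exceeding $\max(1,\mu(a))$. Since $h=O(n)$, condition (\ref{eq:width}) holds. Note that a nonblank entry of a trace determines the weight and width of the corresponding pivot.

These choices are made when a symbol is created and are never revised. Thus, $w^{(h)}$ depends only on the word $w$, and not on the way it was obtained.

\subsection{Ranges of levels}

Fix a power of two $G=O(n)$ such that all heights are less than $G-1$. A \textit{range} is a dyadic interval $R=[i,j)\subseteq[0,G)$. Ranges have $O(\log n)$ different sizes.

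\begin{proposition}\label{prop:epochs}
For every range $R=[i,j)$, the steps can be divided into $\kappa(R)$ intervals, called \emph{epochs}, so that the sequences $(H_h(w))$ and $(T_h(w))$, $\max(0,i-1)\leq h\leq j+2$, take $O(1)$ values on the words $w$ of each epoch. Moreover, $\sum_R\kappa(R)=O(n\log n)$.
\end{proposition}
\begin{proof}
A single step, including the final one, can serve as an epoch. We use single steps for the $O(\log n)$ ranges with $i<3$. For $i\geq3$, put $\Delta=\rho^{i-3}$ and $\Lambda=\rho^{j+5}$. Call an interval of steps \textit{quiet} for $R$ if none of its scales lies in $[\Delta/N,\Lambda]$.

We claim that a quiet interval can serve as an epoch. Apply Proposition~\ref{prop:germs}. For $|w|\leq\Delta$, all the heads in question are empty. Otherwise, $w$ begins with $s\gamma$, where $|s|<\rho^{i-2}$ and $|\gamma|\geq\rho^{j+4}$. By Lemma~\ref{lem:parse}, we have $H_h(w)=H_h(s\gamma)$ for $h\leq j+2$, and $(s\gamma)^{(i-2)}=Z\gamma^{(i-2)}$ with $|Z|<\rho$. The only possible additional cut of this string is the marked position of $\gamma^{(i-2)}$ in $[15\rho,16\rho)$, if there is one. All blocks lie within $\gamma^{(i-2)}$. Hence, given $\gamma$, there are at most two possibilities for $(s\gamma)^{(i-1)}$, and this string determines all higher ones. Tails are treated in the same way, using the statement about inverses.

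Start with the interval of all $n$ steps, and halve every interval that is neither quiet nor a single step. An interval of $m$ steps fails to be quiet for $O(m/r+1)$ ranges of size $r$. So the total number of halvings is at most
\[
\sum_{r}\sum_{m}\frac nm\,O\Bigl(\frac mr+1\Bigr)=O(n\log n),
\]
where $r$ and $m$ run over powers of two.
\end{proof}

\section{The word problem in nearly quadratic time}\label{sec:basic}

We represent a word by its heads and tails at all levels. In this section, we perform an operation in time $\tO(1)$ per level, using Lemma~\ref{lem:tools}. A dictionary connects blocks with their names, weights and widths.

\subsection{Concatenation}

Start with the empty zone $Z_0$. At level $h$, form $S_h$ and find its cuts. Apart from the known cuts of $T_h(u)$ and $H_h(v)$, they lie in an interval of length $33\rho$. Every interval of $\rho$ positions has only one candidate for a local minimum and one for a dominant occurrence, so $O(1)$ queries suffice. Naming the blocks of $S_h$ gives $Z_{h+1}$. Finally, $H_h(uv)$ equals $H_h(u)$ for $h<\eta(u)$, and it is the head of $S_h$ otherwise. Tails are obtained symmetrically.

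\subsection{Cancellation}

We describe left cancellation, $A=PA'$ and $B=PB'$. The procedure uses only the locality and separation of cuts, so right cancellation is its mirror image. We write $Z_h,S_h$ for the strings of the pair $(P,A')$. Everything said about $A$ also applies to $B$.

Let $h^*$ be the least level where $H_h(A)$ and $H_h(B)$ differ or have no cut. The \textit{origin} of level $h$ is the end of the longest common prefix of $A^{(h)}$ and $B^{(h)}$ if $h\leq h^*$, and the position $0$ if $h>h^*$.

\begin{lemma}\label{lem:origin}
We have $\eta(P)\leq h^*\leq\eta(P)+1$. At every level, $Z_h$ starts between $0$ and $17$ cells before the origin.
\end{lemma}
\begin{proof}
The string $P^{(h)}$ is a common prefix of $A^{(h)}$ and $B^{(h)}$. This gives $\eta(P)\leq h^*$, and also the second statement for $h>h^*$. That statement is clear for $h=0$. Assume it for some $h<h^*$. The first cuts of $A^{(h)}$ and $B^{(h)}$ coincide, so their common initial blocks give a common prefix at level $h$. The core of such a block ends no later than $|P^{(h)}|+\rho$. If it is not a block of $P^{(h)}$, its core ends after $|P^{(h)}|-16\rho$. There are at most $17$ such blocks, which proves the statement for $h+1$.

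If $h^*>\eta(P)+1$, then at level $\eta(P)+1$ the common prefix has at most $17$ cells and contains a head with a cut. This is impossible.
\end{proof}

The \textit{context} $C_h(A)$ consists of the $60$ cells of $A^{(h)}$ on each side of the origin, with the origin indicated. If one side has fewer than $60$ cells, we take all of them and call this side \textit{short}.

Define a factor $V_h(A)$ of $A^{(h)}$ as follows. Expand $C_{h+1}(A)$ to level $h$. If its left side is short, add the part of $H_h(A)$ before the cut. If its right side is short, add the part of $T_h(A)$ after the cut. If $A^{(h)}$ has no cut, take the whole string. The cuts of $A^{(h)}$ in $V_h(A)$ are known from the construction. By Lemma~\ref{lem:origin}, each side of $C_{h+1}(A)$ either is short or extends at least $16$ cells beyond $Z_{h+1}$. Hence, as intervals of $A^{(h)}$,
\[
C_h(A)\subseteq S_h\subseteq V_h(A).
\]
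The first inclusion holds because a head or tail with a cut has length at least $32\rho$.

Cancellation consists of two passes.
\begin{enumerate}
\item \textit{Descent.} The contexts at level $G$ are empty. From the contexts at level $h+1$, construct $V_h(A)$ and $V_h(B)$. For $h\leq h^*$, they start at the same position, and the origin is the end of their longest common prefix. For $h>h^*$, they start at the origin. Read off the contexts at level $h$.
\item \textit{Ascent.} The zone $Z_0$ is empty and lies at the origin. Given the position of $Z_h$ relative to the origin, read off $T_h(P)$ and $H_h(A')$ from $V_h(A)$. The blocks of $P^{(h)}$ and $A'^{(h)}$ are recognized from the positions of the cuts, and this gives the position of $Z_{h+1}$.
\end{enumerate}
Finally, $T_h(A')$ equals $T_h(A)$ for $h<\eta(A')$, and equals $H_h(A')$ otherwise.

\section{Counting configurations}\label{sec:count}

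Let $\mathcal M_h$ be the set of symbols that occur in $H_h(w)$ or $T_h(w)$ for a word $w$ of some step.

\begin{lemma}\label{lem:symbols}
We have $\sum_h|\mathcal M_h|=O(n\log n)$.
\end{lemma}
\begin{proof}
A block is a factor of the string $S_h$ of the concatenation that created it. So at most $34$ of its symbols are absent from earlier heads and tails. Every new head or tail is a factor of a string $S_h$ in a concatenation, or of a string $V_h$ in a cancellation. Hence, it adds $O(1)$ symbols to $\mathcal M_h$. By Proposition~\ref{prop:epochs}, there are $O(\kappa([h,h+1)))$ different heads and tails at level $h$.
\end{proof}

A \textit{junction} is one of the following $O(n)$ pairs $(u,v)$: the arguments of a concatenation, a pair $(P,A')$ or $(P,B')$ of a left cancellation, or a corresponding pair of a right cancellation. For a range $R=[i,j)$, we call a junction
\begin{itemize}
\item \textit{exceptional} if $\eta(u)$ or $\eta(v)$ lies in $[i-1,j+3]$;
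\item \textit{two-sided} if both heights exceed $j+3$;
\item \textit{one-sided} otherwise.
\end{itemize}
A junction is exceptional for only $O(\log n)$ ranges.

The \textit{configuration} of a junction on $R$ is the sequence of triples $(T_h(u),Z_h,H_h(v))$ for $i\leq h\leq j$. We say that $S_h$ is \textit{led} by a concatenation $s$ if $T_h(u)$ and $H_h(v)$ have cuts, and $Z_h$ contains an occurrence of $\pi_h(s)$ that is greater than all other occurrences of symbols in $S_h$. If $S_i,\ldots,S_j$ are led by $s$, we obtain the \textit{anonymous configuration} by replacing the pivots of $s$ with $\hole$. It determines the trace of $s$ on $R$.

\begin{proposition}\label{prop:count}
There are sets $\mathcal C_R$ with $\sum_R|\mathcal C_R|=\tO(n)$ such that every junction that is two-sided for $R=[i,j)$ satisfies one of the following conditions:
\begin{enumerate}
\item its configuration belongs to $\mathcal C_R$;
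\item the strings $S_i,\ldots,S_j$ are led by one concatenation, and the anonymous configuration belongs to $\mathcal C_R$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $R$ and put $J=j+2$. We call the zone $Z_J$ of a two-sided junction its \textit{scene}. The expansion of the scene to level $J-1$ extends at least $16\rho$, and hence at least $16$ cells, on each side of $Z_{J-1}$. By downward induction, its expansion to every level $h\leq j$ contains $S_h$. The cuts in these expansions are known. Therefore, as in the ascent,
\begin{itemize}
\item[$(*)$] the scene and the position of $Z_i$ in its expansion determine the configuration.
\end{itemize}

The \textit{source} of a scene is the first concatenation $s$ whose result contains the scene at level $J$. We write $u_s,v_s,Z_h(s),S_h(s)$ for the data of $s$. An occurrence of the scene in that result lies in neither $u_s^{(J)}$ nor $v_s^{(J)}$. So it lies within $34$ cells of $Z_J(s)$, and each $s$ is the source of $O(1)$ scenes.

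Call $s$ \textit{ordinary} if $\eta(u_s),\eta(v_s)>J+1$, and if for all $i\leq h\leq J$ the pivot $\pi_h(s)$ exists and does not belong to $\mathcal M_h$. For an ordinary $s$, replace its pivots by $\hole$ in the triples forming $S_i(s),\ldots,S_J(s)$. We claim that the result takes $\tO(1)$ values in each epoch. The heads and tails at levels $i-1,\ldots,J$ take $O(1)$ values. Given these, Lemma~\ref{lem:pivot} at level $i-1$ and the choice of the width of $\pi_i(s)$ leave $\tO(1)$ possibilities for the anonymous zone at level $i$. This zone determines the higher ones, because the cuts depend only on the relative order of symbols, the pivot is the greatest symbol, and the width of the next pivot is determined by the trace.

\textit{Scenes containing an ordinary pivot.} Suppose that the source $s$ of the scene of our junction is ordinary and that the scene contains $\pi_J(s)$. If $\pi_{h+1}(s)$ occurs in $Z_{h+1}$, where $i\leq h<J$, then $\pi_h(s)$ occurs in $S_h$. Since it is not in $\mathcal M_h$, it occurs in $Z_h$. For $h\leq j$, the string $S_h$ lies in the expansion of the scene, which is a factor of $(u_sv_s)^{(h)}$. Hence, $S_i,\ldots,S_j$ are led by $s$.

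The zone $Z_i$ contains the unique occurrence of $\pi_i(s)$, so it has $O(1)$ possible positions. By $(*)$ and the claim, these junctions have $\kappa(R)\,\tO(1)$ anonymous configurations. We put them in $\mathcal C_R$.

\textit{The number of other scenes.} Let $\mathcal S_R$ be the set of the remaining scenes. We show that $\sum_R|\mathcal S_R|=\tO(n)$ by considering the possibilities for the source $s$.
\begin{enumerate}[(a)]
\item $s$ is ordinary. The scene does not contain $\pi_J(s)$, so the claim leaves $\kappa(R)\,\tO(1)$ possibilities for it.
\item One of $\eta(u_s),\eta(v_s)$ is less than $J$. The scene lies in the first or last $68$ cells of $(u_sv_s)^{(J)}$, and so in its head or tail. There are $O(\kappa(R))$ such scenes.
\item One of these heights equals $J$ or $J+1$. For a given $s$, this happens for $O(\log n)$ ranges.
\item Both heights exceed $J+1$, but $\pi_i(s)$ does not exist. The scene is shorter than $\rho$, so it is contained in the block of $S_J(s)$ in whose core it starts. By the choice of $s$, this block is created by $s$, and so $\pi_{J+2}(s)$ exists. Thus, the lowest pivot of $s$ is at a level in $(i,J+2]$. For a given $s$, this happens for $O(\log n)$ ranges.
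\item $\pi_h(s)\in\mathcal M_h$ for some $i\leq h\leq J$. There are at most $\sum_{h=i}^J|\mathcal M_h|$ such $s$.
\end{enumerate}
The required bound follows from Proposition~\ref{prop:epochs} and Lemma~\ref{lem:symbols}.

\textit{From scenes to configurations.} Form the trie of the expansions of the scenes in $\mathcal S_R$ to level $i$, regarded as sequences of cells. At every vertex with children, call one outgoing edge used by the largest number of scenes \textit{heavy}, and call the others \textit{light}. Crossing a light edge at least halves the number of scenes. Hence, the path of a scene contains $O(\log n)$ light edges.

Consider a junction with the scene in $\mathcal S_R$. Its zone $Z_i$ corresponds to at most $34$ consecutive edges of this path. If one of them is light, then $(*)$ leaves $O(|\mathcal S_R|\log n)$ possibilities for the configuration.

Suppose that all of them are heavy. The part of the path before $Z_i$ is determined by $T_i(u),\ldots,T_{J-1}(u)$: it is formed by the expansions of their parts after the cuts. So these tails and the number of cells in $Z_i$ determine $Z_i$. Together with the heads of $v$, they determine the configuration. There are $O(\kappa(R))$ such configurations. Adding both kinds to $\mathcal C_R$ completes the proof.
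\end{proof}

\section{The word problem in quasilinear time}\label{sec:fast}

A \textit{list} on a range is a sequence of heads, of tails, or of entries of a trace, indexed by the levels of this range. We store a list as the pair of identifiers of its two halves, and use a table to give equal lists equal identifiers. With each list we keep the greatest name occurring in it, and whether its entries all have cuts or are all empty. In time $\tO(1)$, we can restrict a list to a smaller range, find the first difference between two lists, find the first entry without a cut, or splice two lists at a given level.

We perform the operations of Section~\ref{sec:basic} by recursion on ranges, starting from $[0,G)$. On a range of one level, we do the computation directly. On a larger range, we first consult its tables. If this does not give the answer, we have a \textit{miss}: we process the two halves and store the result.

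Skipped levels may contain new pivots, and these are not entered in the dictionary. Instead, we store the trace of every concatenation as a list. If $\pi_h(s)$ and $\pi_{h+1}(s)$ exist, then the block, weight and width of $\pi_{h+1}(s)$ are read from the trace of $s$. To name a block at level $h$, we check whether its greatest symbol is some $\pi_h(s)$ and whether the block equals $\pi_{h+1}(s)$. If not, we use the dictionary. All other symbols will be created in direct computations. Thus, a direct computation still takes time $\tO(1)$.

\subsection{Concatenation}

A call on $R=[i,j)$ receives $Z_i$ and the lists $T(u),H(v)$ on $R$. It returns $Z_j$, the lists of heads and tails of the strings $S_h$, and the trace of the current concatenation on $R$. After a miss, we store one or two entries.

The \textit{exact entry} contains the input, $Z_j$, and the lists of heads and tails. When the same input occurs in a later concatenation, all the blocks involved already exist. We return the stored answer with a blank trace.

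The \textit{anonymous entry} is stored if $S_i,\ldots,S_{j-1}$ are led by one concatenation $s$ and $Z_j$ contains $\pi_j(s)$. It contains the same data with the pivots of $s$ replaced by $\hole$, the trace of $s$ on $R$, and the greatest name $\tau$ of the other symbols in $S_i,\ldots,S_{j-1}$. The condition and the value $\tau$ are obtained from the two halves, so we let every call return them and keep them in exact entries too. The stored heads and tails lie in $T_h(u)$ and $H_h(v)$, and so contain no $\hole$.

Suppose that the input of a call is obtained from the input of an anonymous entry by substituting some $\pi_i(s')$, the greatest symbol of $Z_i$, for $\hole$. We use this entry provided that $\tau<(s',\infty)$ and that either $s'$ is the current concatenation or its trace on $R$ equals the stored one. We return the stored answer with $\pi_j(s')$ substituted for $\hole$. The returned trace is the stored one if $s'$ is current, and is blank otherwise.

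This is correct by induction on the level. The relative order of the symbols in $S_h$ is the same as in the stored computation, and so are the cuts. The blocks not containing $\pi_h(s')$ are the same existing blocks. The remaining block is $\pi_{h+1}(s')$, by the definition of pivots if $s'$ is current, and by the equality of traces otherwise. Its width is determined by the trace.

\begin{lemma}\label{lem:join}
All concatenations together take time $\tO(n)$.
\end{lemma}
\begin{proof}
Each call takes time $\tO(1)$ apart from recursion, so it suffices to count misses. Exceptional junctions cause $O(n\log n)$ of them. For a one-sided junction, $Z_i$ consists of at most $34$ first or last cells of $(uv)^{(i)}$. By Proposition~\ref{prop:epochs}, such calls have $O(1)$ different inputs in each epoch of $R$. For two-sided junctions, every element of $\mathcal C_R$ causes at most one miss on $R$. Indeed, after this miss, the exact or the anonymous entry applies to all further junctions with that configuration. Now apply Proposition~\ref{prop:count}.
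\end{proof}

\subsection{Cancellation}

A cancellation has two junctions, and we have no good bound for the number of pairs of configurations. We therefore store the results for $A$ and $B$ separately. The level $h^*$ is found from the lists of heads.

There are two procedures on $R=[i,j)$. The procedure \textsc{Descend} receives the two contexts at level $j$ and returns those at level $i$. The procedure \textsc{Ascend} also receives the positions of the two zones $Z_i$ relative to the origin. It returns the lists $T(P),H(A'),H(B')$ on $R$ and the positions of the zones $Z_j$. After a miss, \textsc{Descend} calls itself on the upper half and then on the lower half. After a miss, \textsc{Ascend} calls \textsc{Descend} on the upper half, and then calls itself on the lower and the upper half. We start with \textsc{Ascend} on $[0,G)$.

\textit{Records.} The \textit{key} of $A$ on $R$ consists of $C_j(A)$, the list $H(A)$ on $R$ if the left side of $C_j(A)$ is short, and the list $T(A)$ on $R$ if its right side is short. Expand $C_j(A)$ level by level, adding the outer parts of heads and tails on its short sides. In this way, the key determines factors $D_h\supseteq V_h(A)$ of $A^{(h)}$, $i\leq h<j$, together with their cuts. The position of $Z_i$ in $D_i$ determines the ascent for $A$ through $R$.

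Call a list \textit{full} if all its entries have cuts, and \textit{empty} if all of them are empty. Suppose that \textsc{Ascend} has a miss and that each of its three resulting lists is full or empty. Then we store a \textit{record} for $A$: its key, the lists $T(P)$ and $H(A')$, the position of $Z_j$, and the zone $Z_i$. We do the same for $B$. The zones $Z_i$ are passed back by the recursion for this purpose.

The first four components of a record locate $Z_i$ in $D_i$, and we use them as the index of the record. Namely, if $T(P)$ is empty, then $Z_i$ starts at the beginning of $A^{(i)}$. If $T(P)$ is full, then $Z_i$ starts after the part of $A^{(i)}$ corresponding to the cells before $Z_j$, followed by a string that depends only on $T(P)$. The end of $Z_i$ is described symmetrically. Thus, a record describes the ascent from a certain position in $D_i$, and this description is valid for every word with the same key.

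Suppose that $C_j(A)$ has no short side, its greatest symbol is $\pi_j(s)$, and $\pi_i(s)$ exists. The \textit{anonymous key} consists of the trace of $s$ on $R$ and the context with $\pi_j(s)$ replaced by $\hole$. A symbol less than $\pi_{h+1}(s)$ cannot contain $\pi_h(s)$. So the anonymous key determines the strings $D_h$, with the pivots of $s$ replaced by $\hole$, and their cuts. If all names in the two lists of a record are less than $(s,\infty)$, we also store the record under the anonymous key, replacing $\pi_i(s)$ by $\hole$ in $Z_i$. It is then valid for every word with this anonymous key, after the substitution of the appropriate pivot. We always search under both keys.

\textit{Using the records.} Each range keeps a queue of at most $q$ triples $(T(P),H(A'),H(B'))$, where the constant $q$ bounds the number of triples in an epoch. When records are stored, their triple is added unless it is already present, and the oldest triple is dropped if necessary. Each triple is added at most once during an epoch.

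If $i\leq h^*<j$, both procedures have a miss.

Let $j\leq h^*$. We try every triple in the queue whose first list is full, and all $O(1)$ positions for the two zones $Z_j$ that start at the same point, not after the origin. Suppose that both records exist. The heads of $A$ and $B$ on $R$ are equal, and so are the cells before the two zones $Z_j$. Hence, $A^{(i)}$ and $B^{(i)}$ agree up to the common starting point of the two recorded zones $Z_i$. We say that the records \textit{match} if their strings $Z_iH_i$ have at most $17$ initial cells in common. Each of these strings either contains at least $200$ cells or reaches the end of the whole string at level $i$. So matching records reveal the true origin at level $i$, and their strings $T_iZ_iH_i$ contain the true contexts. \textsc{Descend} returns these contexts. \textsc{Ascend} looks for matching records whose zones $Z_i$ have the prescribed positions, and returns their data. If suitable records are not found, we have a miss.

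Let $i>h^*$. Then the origin is $0$, and \textsc{Descend} reads the contexts from the heads. \textsc{Ascend} tries the triples whose first list is empty, and all positions of the zones $Z_j$. Again, it accepts two records if their zones $Z_i$ have the prescribed positions.

In all cases, an accepted record describes the ascent from the true position of $Z_i$, and so the answer is correct. Right cancellations have their own tables.

\begin{lemma}\label{lem:cancel}
All cancellations together take time $\tO(n)$.
\end{lemma}
\begin{proof}
Consider a call of \textsc{Ascend} on $R$ for which neither junction is exceptional; there are $O(n\log n)$ other calls. Its three lists are full or empty. By Lemma~\ref{lem:origin}, we have $j\leq h^*$ if $T(P)$ is full, and $i>h^*$ if it is empty. If the true triple is in the queue and the true records of both junctions are available, then the call succeeds. So each miss adds a triple to the queue or stores a record that was not available.

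There are $O(\kappa(R))$ additions to the queue. For a one-sided junction, $C_j(A)$ and $Z_i$ lie in the first or last $200$ cells of the corresponding strings. Hence, such junctions have $O(1)$ different records in each epoch. For a two-sided junction, $C_j(A)$ lies in $S_j$ and has no short side. Its record is determined by the configuration and one of $18$ positions of the origin. In the second case of Proposition~\ref{prop:count}, the record is stored anonymously, and it is determined in the same way by the anonymous configuration. Therefore, \textsc{Ascend} has $\tO(n)$ misses altogether.

If \textsc{Descend} has a miss on a range, then, by induction from larger ranges, \textsc{Ascend} is later called on this range and has a miss too. During one cancellation, \textsc{Descend} visits a range at most once for each larger range containing it. So it also has $\tO(n)$ misses. Each call takes time $\tO(1)$ apart from recursion.
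\end{proof}

\subsection{The main results}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:labels}]
In Section~\ref{sec:ops}, both word problems were reduced to $O(n)$ concatenations and cancellations. By Lemmas~\ref{lem:join} and~\ref{lem:cancel}, they take time $\tO(n)$. This proves Theorem~\ref{thm:main}.

Two computed words are equal if and only if their lists of heads and tails on $[0,G)$ have the same identifiers. So the $2k$ identifiers of $X_1(t),\ldots,X_k(t)$ can serve as the label $l_t$. This proves Theorem~\ref{thm:labels}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
The center of $F_k$ is trivial. Hence, the action by conjugation and the projection to $Q$ embed $G$ in $\Aut(F_k)\times Q$. Replace each generator of $G$ by fixed words for its two images, and solve the two word problems.
\end{proof}

The algorithm relies on random access to its tables. The algorithm of \cite{BS} for mapping class groups does not need it.

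\begin{question}
Is the word problem in $\Aut(F_k)$ solvable in time $\tO(n)$ by a deterministic multi-tape Turing machine? Is it solvable in linear time by a random access machine?
\end{question}

\end{document}
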